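\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sign}{sign}
\newcommand{\La}{\Lambda}
\newcommand{\QR}{Q_{\mathbb R}}
\newcommand{\QB}{Q_{\mathcal B}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The maximal isotypic component of a tensor representation]{A three-term expansion for the maximal dimension of isotypic components of tensor representations of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

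\begin{abstract}
Mkrtchyan proved that when $c=\sqrt n/N$ is bounded, the largest isotypic component of the representation $(\mathbb C^N)^{\otimes n}$ of $S_n$ has relative dimension between $e^{-\beta\sqrt n}$ and $e^{-\alpha\sqrt n}$ for some positive constants $\alpha<\beta$. We compute the logarithm of this relative dimension with an error $O(\ln^3n)$, uniformly in all $N\geq1$. The answer consists of explicit terms of orders $\sqrt n$, $\ln^4n$ and $\ln^3n\ln\ln n$. The first coefficient is continuous in $c$, while the other two drop by one half at $c=1$. The lower order terms are produced by the points where the limit shape has rational slope. The corresponding expansion for the maximal dimension of an irreducible representation of $S_n$ is obtained as a limiting case.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb Y^n$ be the set of Young diagrams with $n$ cells, and let $V_\lambda$ be the irreducible representation of $S_n$ attached to $\lambda\in\mathbb Y^n$. The Plancherel measure is $\mathbb Pl^n(\lambda)=(\dim V_\lambda)^2/n!$. Vershik and Kerov \cite{VK85} showed that $-n^{-1/2}\ln\mathbb Pl^n(\lambda)$ stays between two positive constants, both for a typical diagram and for a diagram of maximal dimension. Convergence in the typical case was proven by Bufetov \cite{Bu}. Convergence in the maximal case was proven recently by Aggarwal and Elboim \cite{AE}, with an error $O(1/\ln n)$ and a limit defined through a variational problem.

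Now let $S_n$ act on $(\mathbb C^N)^{\otimes n}$ by permuting the factors. The isotypic components $E_\lambda$ are indexed by the set $\mathbb Y^n_N$ of diagrams in $\mathbb Y^n$ with at most $N$ rows. By Schur--Weyl duality and the hook--content formula \cite{Mac}, their relative dimensions are
\begin{equation}\label{eq:P}
\mathbb P^n_N(\lambda)=\frac{\dim E_\lambda}{N^n}=\mathbb Pl^n(\lambda)\prod_{(i,j)\in\lambda}\Big(1+\frac{j-i}N\Big).
\end{equation}
Confirming a conjecture of Olshanski, Mkrtchyan \cite[Theorems 1.1 and 1.2]{M12} extended both bounds of Vershik and Kerov to $\mathbb P^n_N$ with $\sqrt n/N$ bounded. In \cite{M14} he proved convergence in the typical case, when $\sqrt n/N$ has a positive limit different from $1$. For the maximal component this leaves two questions.

\begin{question}
What are the sharp constants in the two-sided bound for $\max_\lambda\dim E_\lambda$?
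\end{question}
\begin{question}
What comes after the term of order $\sqrt n$, and how does it depend on $N$?
\end{question}

\subsection{Main results}
We answer both questions, with no relation imposed between $n$ and $N$. Let $\{r\}$ be the fractional part of $r$, let $\ln_+r=\ln\max(r,1)$, and put
$$
\psi(r)=\{r\}(1-\{r\}),\qquad J(1)=\ln\pi,\qquad J(d)=\ln\frac{d^2}{d^2-1}\quad(d\geq2).
$$
For $c\geq0$ define $\theta_c=\arcsin\min(1,1/c)$ and
$$
\mathfrak e(r)=\sum_{d\geq1}J(d)\psi(dr),\qquad
\alpha(c)=\int_{c-2}^{c+2}\mathfrak e\Big(\frac1\pi\arccos\frac{s+c}{2\sqrt{1+cs}}\Big)ds .
$$
The function $\alpha$ is positive and continuous.

\begin{theorem}\label{thm:main}
For all $n\geq2$ and $N\geq1$, with $c=\sqrt n/N$,
$$
\ln\frac{\max_{\lambda\in\mathbb Y^n_N}\dim E_\lambda}{N^n}
=-\alpha(c)\sqrt n+\frac{\theta_c}{48\pi^5}\Big(\ln^4\frac{\sqrt n}{\ln n}+\ln_+^4\frac{(1-c)^2\sqrt n}{\ln n}\Big)+O(\ln^3n).
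$$
The implied constant is absolute.
\end{theorem}

In particular, if $\sqrt n/N\to c\in[0,\infty)$, then the quantity bounded in \cite[Theorem 1.1]{M12} converges to $\alpha(c)$. For fixed $c$ the middle term equals, up to $O(\ln^3n)$,
$$
\frac{T(c)}{768\pi^4}\big(\ln^4n-8\ln^3n\,\ln\ln n\big),\qquad
T(c)=\begin{cases}1,&c<1,\\ 1/2,&c=1,\\ \frac2\pi\arcsin\frac1c,&c>1.\end{cases}
$$
The theorem also resolves the discontinuity at $c=1$. If $|c-1|=n^{-\kappa}$ with $0<\kappa\leq1/4$, the coefficient of $\ln^4n$ is $(1+(1-4\kappa)^4)/(1536\pi^4)$.

Since the error is uniform, we may let $N\to\infty$.

\begin{corollary}\label{cor:Pl}
We have
$$
\ln\frac{\max_{\lambda\in\mathbb Y^n}\dim V_\lambda}{\sqrt{n!}}=-\frac{\alpha(0)}2\sqrt n+\frac{\ln^4n}{1536\pi^4}-\frac{\ln^3n\,\ln\ln n}{192\pi^4}+O(\ln^3n),
$$
where $\alpha(0)=\sum_{d\geq1}J(d)\big(\frac{8d^2}{\pi^2}-\frac{4d}\pi\cot\frac\pi{2d}\big)\approx1.4007$.
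\end{corollary}

In this normalization the error in \cite{AE} is $O(\sqrt n/\ln n)$.

\subsection{The limit shape}
From now on $n$ is large and $\La=\ln n$. The constants in $O$, $\lesssim$ and $\asymp$ are absolute.

Let $w_\lambda(x)$ be the number of cells of $\lambda$ of content $x\in\mathbb Z$, and let $h_\lambda(x)=w_\lambda(x)+x_+$. This identifies Young diagrams with the sequences $h$ that equal $x_+$ for large $|x|$ and have steps $\nabla h(x)=h(x+1)-h(x)$ in $\{0,1\}$. The diagram has at most $N$ rows exactly when $h(-N)=0$.

In these coordinates Biane's limit shape \cite{Bi}, denoted $\Omega_c$ in \cite{M12}, becomes the function $H(x)=\sqrt n\,\Omega_c(x/2\sqrt n)+x/2$. It satisfies $\int(H(x)-x_+)dx=n$. Put
$$
\rho=H',\qquad a=(c-2)\sqrt n,\qquad b=(c+2)\sqrt n,\qquad x_*=(c^2-2)N.
$$
Then $H=0$ on $(-\infty,-N]$ and $H(x)=x$ on $[b,\infty)$. On $[-N,a]$ we have $H=0$ if $c\leq1$ and $H(x)=x+N$ if $c>1$. On $(a,b)$, with $s=x/\sqrt n$,
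\begin{equation}\label{eq:rho}
\cos\pi\rho(x)=-\frac{s+c}{2\sqrt{1+cs}},\qquad
\rho'(x)=\frac{x-x_*}{2\pi(x+N)\sqrt{(x-a)(b-x)}} .
\end{equation}
The total variation of $\rho$ on $\mathbb R$ is at most $2$.

Let $\Sigma=\{a,b\}$ if $c\leq1$ and $\Sigma=\{-N,a,x_*,b\}$ if $c>1$. In both cases $\Sigma\subset[-3n,3n]$. Define
$$
W(x)=\max(1,\dist(x,\Sigma)),\qquad \cO=\{x\in(a,b):W(x)>1\},\qquad L(x)=1/|\rho'(x)| .
$$
On $\cO$ we have
\begin{equation}\label{eq:L}
|L'|\leq3L/W,\qquad W\lesssim L\min(\rho,1-\rho),\qquad L\lesssim n^2 .
\end{equation}
The first and third bounds are read off from \eqref{eq:rho}. By the first, $L\asymp L(x)$ within distance $W(x)/2$ of $x$, and this gives the second. The set $\cO$ splits into $O(\La)$ intervals, which we call \emph{pieces}, on each of which $W$ and $L$ vary by bounded factors. The middle term of Theorem \ref{thm:main} will arise as
$$
\Gamma=\frac1{48\pi^4}\int_{\cO}\ln_+^4\Big(\frac{L(x)}\La\Big)\frac{dx}{L(x)} .
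$$

\begin{lemma}\label{lem:Gamma}
The number $\Gamma$ differs from the middle term of Theorem \ref{thm:main} by $O(\La^3)$. Moreover, on $\cO$ the distance from $\rho$ to $\{0,\theta_c/\pi,1-\theta_c/\pi,1\}$ is $O(W/L)$.
\end{lemma}

\begin{proof}
Put $\theta=\pi\min(\rho,1-\rho)$, $S=(1-c^2\sin^2\theta)^{1/2}$ and $y=\sqrt{1+cs}$. By \eqref{eq:rho}, each $\theta\in(0,\theta_c)$ is attained at $y_+=c\cos\theta+S$ and, if $c\neq1$, at $y_-=|1-c^2|/y_+$. On both branches
$$
|d\ln y/d\theta|=c\sin\theta/S,\qquad L=2\pi\sqrt n\,y^2\sin\theta/S .
$$
Let $\tau=\min(\theta,\theta_c-\theta)$. We have $S\leq y_+\leq1+c\lesssim1/\theta$ and $S^2\sin^2\theta_c\geq\sin(\theta_c-\theta)\sin(\theta_c+\theta)$. Hence, up to $O(1+|\ln\tau|)$, $\ln L$ equals $\ln\sqrt n$ on the first branch and $\ln((1-c)^2\sqrt n)$ on the second. Since $dx/L=|d\theta|/\pi$ and $(a,b)\setminus\cO$ would contribute $O(1)$ to $\Gamma$, the first claim follows.

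The same formulas give $|d\ln L/d\theta|\lesssim1/\tau$. So changing $\theta$ by $\pm\tau/2$ moves $x$ by $\gtrsim L\tau$ without meeting $\Sigma$. Thus $W\gtrsim L\tau$.
\end{proof}

\subsection{Outline of the article}
In Section \ref{sec:formula} we write $-\ln\mathbb P^n_N(\lambda)$ in terms of a quadratic form in $h_\lambda-H$. This is a lattice version of the Sobolev norm formulas of \cite{VK85,M12}. Since $h_\lambda$ is integer valued, the form splits into a constant, a linear term, and nonnegative defects. The constant gives $\alpha(c)\sqrt n$. The convexity behind this splitting is the one used by Hubbard \cite{Hu} and by Pokrovsky and Uimin \cite{PU} to find ground states of one-dimensional lattice gases. The description of the leading coefficient as an integral of a local energy along the limit shape appears, for the Plancherel measure, in \cite{AE}.

The linear term is a force concentrated near the points where $\rho$ is a fraction $p/q$ with small denominator. This reflects the locking at rational densities familiar from \cite{BB}. In Section \ref{sec:blocks} we show that the defects control the averages of $h_\lambda-H$ over suitable blocks, with a sharp constant. In Section \ref{sec:force} we compute the dual Sobolev norm of the force. An optimal diagram responds to the force only on scales above $\sqrt{\La L/q}$, and this is the source of the term $\ln^3n\ln\ln n$. The matching bounds are proven in Section \ref{sec:proof}.

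\section{A Lattice Formula for the Measure}\label{sec:formula}

For finitely supported sequences and for compactly supported Lipschitz functions, respectively, put
$$
Q(f)=\sum_{x<y}J(y-x)(f(y)-f(x))^2,\qquad \QR(f)=\iint_{x<y}\Big(\frac{f(y)-f(x)}{y-x}\Big)^2dx\,dy .
$$
The same letters denote the associated bilinear forms. We write $\langle f,g\rangle=\sum_xf(x)g(x)$. Recall that $\QR(f)=-\iint\ln|x-y|f'(x)f'(y)\,dx\,dy$ \cite[Lemma 4]{VK85}.

\begin{proposition}\label{prop:formula}
There are a number $\gamma(c)$ depending only on $c$ and a function $Y$ vanishing on $[a,b]$ such that for every $\lambda\in\mathbb Y^n_N$ the sequence $v=h_\lambda-H$ satisfies $Yv\geq0$ and
$$
-\ln\mathbb P^n_N(\lambda)=n\gamma(c)+Q(v)+\langle Y,v\rangle+O\Big(\La+\sum_x\frac{|v(x)|}{W(x)}\Big).
$$
\end{proposition}

We will see in Section \ref{sec:proof} that $\gamma(c)=0$.

\begin{proof}
Let $g(r)=\ln|r|$ for integers $r\neq0$, and $g(0)=-\ln2\pi$. Telescoping gives $\sum_dJ(d)\min(d,|r|)=g(r)-g(0)$, whence $Q(f)=-\sum_{x,y}g(x-y)\nabla f(x)\nabla f(y)$. In Frobenius coordinates $\lambda=(p_i\,|\,q_i)$ we have the classical formula
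$$
\frac{\dim V_\lambda}{n!}=\frac{\prod_{i<j}(p_i-p_j)(q_i-q_j)}{\prod_{i,j}(p_i+q_j+1)\prod_ip_i!\,q_i!}.
$$
The sequence $\nabla w_\lambda$ equals $-1$ at the points $p_i$, equals $1$ at the points $-q_i-1$, and vanishes elsewhere. So \eqref{eq:P} becomes
$$
-\ln\mathbb P^n_N(\lambda)=\mathcal E(w_\lambda)-\ln n!,\qquad
\mathcal E(w)=Q(w)+\sum_{x>-N}\big(2g(x)-\ln(1+x/N)\big)w(x).
$$
Let $w_0=H-x_+$, and let a hat denote piecewise linear interpolation from $\mathbb Z$. Summation by parts gives
\begin{equation}\label{eq:expand}
\mathcal E(w_0+v)=\mathcal E(w_0)+Q(v)+\sum_{x>-N}v(x)\Big(2\int\hat g(x-s)\,d\rho(s)-\ln(1+x/N)\Big).
\end{equation}

\emph{The linear term.} We have $|\hat g(t)-\ln|t||\lesssim(1+t^2)^{-1}+\ln_+(1/|t|)$. Also $|\rho'|\lesssim1/W$ on $\cO$. Finally, $|\rho'(s)|\lesssim\dist(s,\{a,b\})^{-1/2}$ for $s\geq\frac12-N$, by \eqref{eq:rho} and the identity $(x_*+N)^2=(a+N)(b+N)$. Therefore the bracket in \eqref{eq:expand} equals $Y_0(x)+O(1/W(x))$, where
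$$
Y_0(x)=2\int\ln|x-s|\,d\rho(s)-\ln(1+x/N).
$$
Comparing jumps across $[a,b]$, residues at $-N$ and behavior at infinity, we find
$$
2\int\frac{d\rho(s)}{z-s}-\frac1{z+N}=\frac{z-x_*}{(z+N)\sqrt{(z-a)(z-b)}},
$$
where the root is asymptotic to $z$. So $Y_0$ equals a constant $\mu$ on $[a,b]$. The function $Y=Y_0-\mu$ is positive on $(b,\infty)$ and has the sign of $1-c$ on $(-N,a)$. Set $Y=0$ on $(-\infty,-N]$. Since $x_+\leq h_\lambda(x)\leq(x+N)_+$, we get $Yv\geq0$.

Let $\zeta=\hat w_0-w_0$. On each cell $[x,x+1]$ both $|\zeta|$ and $|\zeta'|$ are bounded by the oscillation of $\rho$ on that cell. Hence $\QR(\zeta)\lesssim\|\zeta\|_2\|\zeta'\|_2\lesssim1$ and $\sum v=-\int\zeta=O(1)$. The integral of $|Y_0|$ over a cell in $[-3n,3n]\cap[-N,\infty)$ is $O(\La)$. So $\mu\sum v$ and $\int Y_0\zeta$ are $O(\La)$.

\emph{The constant term.} Let $\mathcal E_{\mathbb R}(w)=\QR(w)+\int(2\ln|x|-\ln(1+x/N))w(x)dx$ and
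$$
k(r)=\int_{-1}^1(1-|t|)\ln|r+t|\,dt-g(r).
$$
Then $|k(r)|\lesssim(1+r^2)^{-1}$, and $\sum_rk(r)=0$ by Stirling's formula. Consequently
$$
\mathcal E(w_0)-\mathcal E_{\mathbb R}(\hat w_0)=-\frac12\sum_{x,y}k(x-y)(\nabla w_0(x)-\nabla w_0(y))^2+\sum_x(k(x+N)-2k(x))w_0(x).
$$
This is $O(\La)$, because $w_0$ is $1$-Lipschitz and supported in $[-3n,3n]$, and $\nabla w_0$ has bounded variation. Next,
$$
\mathcal E_{\mathbb R}(\hat w_0)-\mathcal E_{\mathbb R}(w_0)=\QR(\zeta)+\int Y_0\zeta=O(\La).
$$
By scaling, $\mathcal E_{\mathbb R}(w_0)=n\ln n-n+n\gamma(c)$ for some $\gamma(c)$. Stirling's formula completes the proof.
\end{proof}

\subsection{Splitting the quadratic form}
Let $v$ be finitely supported, with $H+v$ integer valued. To an \emph{edge} from $x$ to $x+d$, where $d\geq1$, attach the numbers
$$
m=m_d(x)=H(x+d)-H(x),\qquad t=v(x+d)-v(x),\qquad k=m+t\in\mathbb Z .
$$
Put $\sigma_d(x)=1-2\{m\}$ and $\chi_{d,p}(x)=\one_{m\geq p}$ for $p\in\mathbb Z$. Then $t^2=\psi(m)+\sigma_d(x)t+\cD$, where the \emph{defect} $\cD$ of the edge is
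\begin{equation}\label{eq:defect}
\cD=\lceil t\rceil(\lceil t\rceil-1)=2\sum_p\big((k-p)_+-(k-p)\chi_{d,p}(x)\big)\geq0 .
\end{equation}
Note that $\cD\geq\lceil|t|\rceil(\lceil|t|\rceil-1)$, so $|t|\leq1+\sqrt{\cD}$. Summing over edges gives
\begin{equation}\label{eq:split}
Q(v)=\Psi+\langle F,v\rangle+\sum_{x,d}J(d)\cD,
\end{equation}
$$
\Psi=\sum_{x,d}J(d)\psi(m_d(x)),\qquad F(x)=\sum_dJ(d)\big(\sigma_d(x-d)-\sigma_d(x)\big).
$$
We call $F$ the \emph{force}.

\begin{lemma}\label{lem:Psi}
$\Psi=\alpha(c)\sqrt n+O(\La^2)$.
\end{lemma}

\begin{proof}
We have $\alpha(c)\sqrt n=\sum_dJ(d)\int\psi(d\rho(x))dx$. The terms with $d>n$ contribute $O(1)$ to both sides, since $H$ is an integer at integers outside $[a,b]$.

Let $d\leq n$. The variation of $m_d$ is $O(d)$, so $\sum_x\psi(m_d(x))=\int\psi(m_d(x))dx+O(d)$. Points within $O(d)$ of $\Sigma$ contribute $O(d)$ to both integrals, and other points outside $[a,b]$ contribute nothing. At the remaining points $m_d(x)=d\rho(\tau(x))$ with $\tau(x)\in[x,x+d]$, and $\tau'=1+O(d/W)$ by \eqref{eq:L}. After changing variables, the two integrals differ by $O(d\La)$. Now multiply by $J(d)$ and sum.
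\end{proof}

\section{Blocks and Rational Slopes}\label{sec:blocks}

Fractions written $p/q$, with or without indices, are reduced. For $x\in\cO$ define
$$
R_0(x)^2=\min_{p/q}\Big(q^2+\frac{L(x)}q+L(x)|q\rho(x)-p|\Big)\leq1+2L(x),
$$
and put $R_0=\infty$ elsewhere. Let $R=\max(1,\min(R_0,\varepsilon W))$, where $\varepsilon$ is a small absolute constant. Call $x$ \emph{regular} if $R_0(x)\leq\varepsilon W(x)$.

Each expression $r^2$ under the minimum satisfies $|(r^2)'|\leq r+3r^2/W$. Hence $R$ is $\frac23$-Lipschitz. Distinct fractions $p/q$ and $p'/q'$ differ by at least $1/qq'$. Applying this with $p/q$ optimal, we see that at a regular point every fraction $p'/q'$ satisfies
\begin{equation}\label{eq:repel}
1/q'\leq R^2/L+R\,|\rho-p'/q'| .
\end{equation}

Starting from $0$ and moving in both directions, cut $\mathbb R$ into consecutive \emph{blocks} $B_j=[x_j,x_{j+1})$ with integer endpoints, as follows. Let $x_B$ be the endpoint from which the block $B$ is laid off. If $x_B$ is regular, then $|B|$ is the largest multiple of the optimal $q$ not exceeding $R(x_B)$, and $B$ is called \emph{regular}. Otherwise $|B|=\lfloor R(x_B)\rfloor$, and $B$ is called \emph{singular}. When dealing with sequences we identify an interval with its integer points.

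Write $R_B,L_B,W_B,\rho_B$ for the values at $x_B$. Let $B^*$ be the union of $B$ and its five neighbors on each side. Then $R\asymp|B|$ on $B^*$, with constants independent of $\varepsilon$. Fix $\varepsilon$ so small that $B^*$ lies within $W_B/10$ of $x_B$ whenever $R_B>1$. Singular blocks have $|B|\asymp W_B$.

Put $\delta_B=R_B^2/L_B$ for regular blocks and $\delta_B=1$ for singular ones. In all cases
\begin{equation}\label{eq:osc}
\delta_B\lesssim1,\qquad \osc_{B^*}\rho\lesssim\delta_B/|B| .
\end{equation}
Sums over $B$ will run over the blocks in $[-6n,6n]$. We have $\sum_B|B|/W_B\lesssim\La$, so only $O(\La)$ of these are singular.

\subsection{Counting fractions}

\begin{lemma}\label{lem:triangle}
Let $p'/q'$ have the least denominator in an interval $T$. The sum of $1/d$ over the integer points $(d,p)$ with $1\leq d\leq D$ and $p/d\in T\setminus\{p'/q'\}$ is $O(D|T|)$.
\end{lemma}

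\begin{proof}
If there is such a point with $d\leq D'$, then the integer points of the triangle $0\leq d\leq D'$, $p\in dT$ are not collinear. By Pick's formula their number is $O(D'^2|T|)$. Sum over dyadic $D'$.
\end{proof}

Call $(d,p)$ \emph{resonant} for $B$ if $m_d(x)=p$ for some real $x$ with $[x,x+d]\subset B^*$. Then
\begin{equation}\label{eq:res}
\sum_{(d,p)\text{ resonant for }B}\frac1d\lesssim\La\delta_B .
\end{equation}
For regular $B$ this follows from Lemma \ref{lem:triangle}, \eqref{eq:repel} and \eqref{eq:osc}. For singular $B$ it holds because \eqref{eq:osc} leaves $O(1)$ values of $p$ for each $d$.

Put $\eta(r,\omega)=\min_{p/q}(1/q+|qr-p|+q\omega)$.

\begin{lemma}\label{lem:sums}
We have
$$
\int_\cO\frac{R^3}{L^2}dx\lesssim\La,\qquad \sum_B\delta_B^2\lesssim\La,\qquad
\int_{\cO\cap\{W\geq\ell\}}\eta(\rho,\ell/L)^2\,\frac{dx}\ell\lesssim\La\quad\text{for }\ell\gtrsim1 .
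$$
\end{lemma}

\begin{proof}
Let $s\geq\omega$. Dirichlet's theorem gives $q\leq s/\omega$ with $|qr-p|\leq\omega/s$, so that $\eta(r,\omega)\leq2/q+s$. If $\eta(r,\omega)>3s$, then $q<1/s$. For an interval $T$ it follows that
\begin{equation}\label{eq:weak}
|\{r\in T:\eta(r,\omega)>3s\}|\lesssim\sum_{q<1/s}(q|T|+1)\frac\omega{sq}\lesssim\frac\omega{s^2}(|T|+\sqrt s)\,\one_{s<1}.
\end{equation}
Fix a piece, let $T$ be its image under $\rho$, and change variables to $r=\rho(x)$. Up to bounded factors, $L$ may be treated as a constant.

Since $\eta\geq2\sqrt\omega$, summing \eqref{eq:weak} over $O(\La)$ dyadic values of $s$ shows that the piece contributes $O(\La|T|+1)$ to the last integral. Next, $R_0>\ell$ implies $\eta(\rho,\ell/L)>\ell^2/L$. Apply \eqref{eq:weak} with $\omega\asymp\ell/L$ and $s\asymp\ell^2/L$, and sum over dyadic $\ell$. This gives the same bound for the first integral; the points with $R\lesssim1$ contribute $O(|T|)$. Now sum over the pieces. The second estimate follows from the first.
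\end{proof}

\subsection{Equidistribution and defects}
Let $I$ be a finite interval of integers and let $X$ be uniform in $I$. Define $\disc I$ as the infimum of the numbers $\delta$ for which $H(X)$ can be coupled with a uniform point of $\mathbb R/\mathbb Z$ so that they are always within $\delta$ of each other modulo $1$. By the monotone coupling, $\disc I$ is at most the usual discrepancy.

Let $B$ be regular, with optimal fraction $p/q$, and let $R_B\lesssim D\leq W_B/2$. On any $q$ consecutive integers within distance $D$ of $x_B$ we have
\begin{equation}\label{eq:AP}
H(y)=\mathrm{const}+yp/q+O(R_BD/L_B),\qquad\text{and also}\quad 1/q\lesssim R_BD/L_B .
\end{equation}
Since $q$ divides $|B|$, we get $\disc B\lesssim\delta_B$. This is trivially true for singular blocks as well.

For subintervals put $\Delta_B=\max_{I\subset B}|I|\disc I/|B|$. We claim that
\begin{equation}\label{eq:Delta}
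\sum_B\delta_B\Delta_B\lesssim\La^2 .
\end{equation}
Indeed, on a regular block $H$ is within $O(\delta_B)$ of a linear function of slope $\rho(x)$, for any $x\in B$. The Erd\H os--Tur\'an inequality \cite[Chapter 2, Theorem 2.5]{KN} gives
$$
\Delta_B\lesssim\delta_B+\frac{S(\rho(x))}{|B|},\qquad S(r)=\sum_{k\leq n}\frac1k\min\Big(n,\frac1{\dist(kr,\mathbb Z)}\Big).
$$
So the sum in \eqref{eq:Delta} is $\lesssim\La+\int_\cO S(\rho)|\rho'|dx\lesssim\La^2$.

Write $v_I$ for the mean of $v$ on $I$, and $\cD(I,I')$ for the mean defect of the edges joining two disjoint intervals $I$ and $I'$.

\begin{lemma}\label{lem:coupling}
$|v_I-v_{I'}|\leq\cD(I,I')^{1/2}+2\disc I+2\disc I'$.
\end{lemma}

\begin{proof}
Assume $v_I\geq v_{I'}$ and let $\delta>\disc I+\disc I'$. We have $v\equiv-H$ modulo $1$, and the uniform law is invariant under rotation by $\delta$. So uniform points $X_1\in I$ and $X_1'\in I'$ can be coupled so that
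$$
K_1<v(X_1)-v(X_1')<K_1+2\delta
$$
for a random integer $K_1$. Let $(X_2,X_2',K_2)$ be an independent copy, and put $j_1=\lceil|v(X_1)-v(X_2')|\rceil$ and $j_2=\lceil|v(X_2)-v(X_1')|\rceil$. Then $j_1+j_2\geq K_1+K_2+1$. If $K_1,K_2>0$, it follows that
$$
j_1(j_1-1)+j_2(j_2-1)\geq\tfrac12(K_1+K_2)^2-\tfrac12\geq2K_1K_2-\tfrac12 .
$$
The left side is a nonnegative integer, so in all cases it is at least $2(K_1)_+(K_2)_+$. Taking expectations gives $\cD(I,I')^{1/2}\geq\mathbb E(K_1)_+\geq v_I-v_{I'}-2\delta$.
\end{proof}

\subsection{Major points}
A point $\xi\in\cO$ is \emph{rational} if $\rho(\xi)=p/q$. In statements about such a point, $L$ and $W$ mean $L(\xi)$ and $W(\xi)$. Each denominator $q$ belongs to at most $2q$ points, so the sum of $q^{-2}$ over the rational points with $q\leq n$ is $O(\La)$. Two rational points satisfy
\begin{equation}\label{eq:sep}
0<|\xi-\xi'|\leq W/2\quad\Longrightarrow\quad|\xi-\xi'|\gtrsim L/qq' .
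\end{equation}
Call $\xi$ \emph{major} if $\La^{10}q^3\leq L\leq q^2W$. For major $\xi$ put
$$
\ell_\xi=\sqrt{\La L/q},\qquad \ell_\xi^+=\frac L{\La q^2},\qquad\text{so that}\quad \La^3\ell_\xi\leq\ell_\xi^+\leq W/\La .
$$
We will use the following facts.
\begin{itemize}
\item[(M1)] The intervals $[\xi-\La\ell_\xi,\xi+\La\ell_\xi]$ are pairwise disjoint. Every other rational point within $O(\ell_\xi^+)$ of $\xi$ has denominator $\gtrsim\La q$.
\item[(M2)] If $|x-\xi|\leq W/2$, then $R_0(x)^2\lesssim L/q+q|x-\xi|$. In particular, points within $O(\ell_\xi^+)$ of $\xi$ are regular and have $R\lesssim\ell_\xi/\sqrt\La$.
\item[(M3)] If $|x-\xi|\lesssim\ell$ with $\ell_\xi\leq\ell\leq\ell_\xi^+$, then $R(x)\gtrsim L/q\ell$. In particular, $R\gtrsim\ell_\xi/\La$ within $O(\ell_\xi)$ of $\xi$.
\end{itemize}
Fact (M1) follows from \eqref{eq:sep}; an intersection would force $L\lesssim\La^3qq'^2\lesssim L/\La^7$. Fact (M2) follows from the definition of $R_0$, and (M3) from \eqref{eq:repel}.

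\section{The Force}\label{sec:force}

\subsection{Spreading the force}
We spend the defects of short edges to make $F$ smoother. Define $\tilde\chi_{d,p}$ by modifying $\chi_{d,p}$ as follows. On each block $B_j$ with $d\leq|B_{j+1}|$, replace $\chi_{d,p}$ by the linear interpolation of its values at $x_j$ and $x_{j+1}$. We call this an \emph{ordinary} modification.

There is one exception. For a major point $\xi$, let $U_\xi$ be the union of the blocks meeting $[\xi-\ell_\xi,\xi+\ell_\xi]$. If $p/d=\rho(\xi)$ and $d\leq\ell_\xi/\La^2$, then on $U_\xi$ we interpolate linearly between the two ends of $U_\xi$ instead. We call this a \emph{special} modification. By (M3), every modified edge joins equal or adjacent blocks.

Put $\tilde\sigma_d=\sigma_d+2\sum_p(\tilde\chi_{d,p}-\chi_{d,p})$, which is $O(1)$ by \eqref{eq:osc}. Define $\tilde F$ from $\tilde\sigma$ in the same way as $F$ from $\sigma$. Let $G_\xi$ be the part of $\tilde F-F$ coming from the special modifications at $\xi$. Each function $\chi_{d,p}$ involved has a single jump in $U_\xi$, within $d+1$ of $\xi$. Summation by parts gives
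\begin{equation}\label{eq:G}
\langle G_\xi,f\rangle=\sign\rho'(\xi)\,\mu_\xi\,(f^{(1)}-f^{(2)}),\qquad
\mu_\xi=2\sum_{q|d,\ d\leq\ell_\xi/\La^2}dJ(d)=\frac2q\Big(\ln\frac{\ell_\xi}{q\La^2}+O(1)\Big).
\end{equation}
Here $f^{(1)}$ is an average of values of $f$ within $2\ell_\xi/\La^2$ of $\xi$, and $f^{(2)}$ is an average, with weights $O(1/\ell_\xi)$, of values within $2\ell_\xi$ of $\xi$.

Let $d_{ij}$ be the diameter of $B_i\cup B_j$, and put
$$
K_{ij}=|B_i||B_j|/d_{ij}^2,\qquad \epsilon_B=\La(\delta_B+|B|/W_B).
$$
By comparison with an integral and by Lemma \ref{lem:sums},
\begin{equation}\label{eq:rows}
\sum_jK_{ij}(d_{ij}/|B_i|)^{1/2}\lesssim1,\qquad\sum_B\epsilon_B^2\lesssim\La^3 .
\end{equation}

\begin{lemma}\label{lem:spread}
{\rm(i)} If $v$ is finitely supported and $H+v$ is integer valued, then
$$
Q(v)\geq\Psi+\langle\tilde F,v\rangle+\sum_{j\geq i+2}K_{ij}\cD(B_i,B_j)-O(\La^3).
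$$

{\rm(ii)} On the union of a block $B\subset[-6n,6n]$ and its two neighbors, $\tilde F=F_1+F_2$, where $F_1$ has variation $O(\La\delta_B/|B|)$ and $|F_2|\lesssim\La/W_B$. For singular $B$ one can take $F_1=0$. In particular, $\tilde F$ has oscillation $O(\epsilon_B/|B|)$ on this union.

{\rm(iii)} For finitely supported $f$, we have $|\langle\tilde F-F-\sum_\xi G_\xi,f\rangle|\lesssim\sum_B\epsilon_B|B|\max_{B^*}|\nabla f|$.
\end{lemma}

\begin{proof}
(i) Since $(k-p)_+\geq(k-p)\tilde\chi_{d,p}$, formula \eqref{eq:defect} gives
$$
\cD\geq(\tilde\sigma_d-\sigma_d)t-2\sum_p|\tilde\chi_{d,p}-\chi_{d,p}|\,|m-p| .
$$
An ordinary modification changes $\chi_{d,p}$ on $B$ only if $B\subset[-6n,6n]$ and $(d,p)$ is resonant for $B$. In that case $|m-p|\lesssim d\delta_B/|B|$. By \eqref{eq:res} the loss on $B$ is $O(\La\delta_B^2)$. For a special modification $|m-p|\lesssim d\ell_\xi/L$, so the loss at $\xi$ is $O(\La\ell_\xi^2/qL)=O(\La^2/q^2)$. The losses add up to $O(\La^3)$. Use \eqref{eq:split}, with $J(d)\geq d^{-2}$ on the edges between nonadjacent blocks.

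(ii) Let $d_0\asymp|B|$ be the least length of a block in $B^*$. Let $r_d$ be the number of $p$ for which $(d,p)$ is resonant for $B$. For $d\leq d_0$ the function $\tilde\sigma_d+2m_d$ is, on the relevant blocks, continuous and piecewise linear with $O(1)$ corners. Its slopes are $O(r_d/|B|)$. There is an additional slope $O(1/\ell_\xi)$ if $B^*$ meets some $U_\xi$ and $q|d$. This happens for at most one $\xi$, and then $1/q\ell_\xi\lesssim\delta_B/|B|$ by (M3).

If $B$ is singular, then $|\tilde\sigma_d(x-d)-\tilde\sigma_d(x)|\lesssim\min(1,d/|B|)$ for all $d$, and so $|\tilde F|\lesssim\La/W_B$.

If $B$ is regular, let $F_2$ consist of the terms with $d>W_B/4$. For a piecewise linear $f$ with $O(1)$ corners, the variation of $f(x-d)-f(x)$ is $O(d\max|f'|)$. Also $m_d$ is monotone, with variation $O(d\delta_B/|B|)$. By \eqref{eq:res}, the terms of $F_1$ with $d\leq d_0$ have total variation $O(\La\delta_B/|B|)$.

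For $d_0<d\leq W_B/4$ no special modification occurs. The variation of $\tilde\sigma_d(x-d)-\tilde\sigma_d(x)$ is then bounded by a constant times $dR_B/L_B$ plus the number of integers within $O(dR_B/L_B)$ of $H(x_B\pm d)-H(x_B)$. Group the values $d\asymp D$ into runs of $q$ and use \eqref{eq:AP}. The sum of these variations is $O(D^2R_B/L_B)$. So each dyadic range of $d$ contributes $O(\delta_B/|B|)$.

(iii) The ordinary modification of $\chi_{d,p}$ on $B$ contributes $O(dJ(d)|B|\max_{B^*}|\nabla f|)$. Apply \eqref{eq:res}.
\end{proof}

Let $\mathcal A$ be the union of the blocks meeting $[-4n,4n]$. If $f$ is supported in $\mathcal A$ and has variation $O(1)$, then
\begin{equation}\label{eq:crude}
|\langle\tilde F,f\rangle|\lesssim\sum_dJ(d)\min(d,n)\lesssim\La .
\end{equation}
Define a step function $\bar F$ on $\mathbb R$ as follows. On each block in $\mathcal A$ it is the mean of $\tilde F$. On the next block to the right it is the constant that makes $\int\bar F=0$; this constant is $O(\La/n)$ by \eqref{eq:crude}. Elsewhere it is zero. Write $\bar F[f]=\int\bar Ff$.

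\subsection{The norm of the force}
Fix a smooth real function $\phi$ supported in $[-1,1]$, with $\int\phi=0$ and $\int\phi^2=\pi^{-2}$. For $z\in\mathbb R$ and $\ell>0$ put
$$
\phi_{z,\ell}(x)=\phi\Big(\frac{x-z}\ell\Big),\qquad d\nu=\frac{dz\,d\ell}{\ell^2},\qquad f^\flat(x)=\int_x^{x+1}f .
$$
The form $\QR$ has Fourier multiplier $\pi|\cdot|$. Plancherel's theorem therefore gives Calder\'on's identities (see \cite[Section 2.4]{Da}) in the form
\begin{equation}\label{eq:frame}
\QR(f)=\int\QR(\phi_{z,\ell},f)^2d\nu,\qquad \bar F[f]=\int\bar F[\phi_{z,\ell}]\,\QR(\phi_{z,\ell},f)\,d\nu .
\end{equation}
For a rational point $\xi$ put
$$
M_\xi(z,\ell)=-\sign\rho'(\xi)\,\frac2q\,\ln_+\Big(\frac L{q^2\ell}\Big)\phi_{z,\ell}(\xi).
$$
For major $\xi$ let $\mathcal C_\xi=\{(z,\ell):\ell_\xi\leq\ell\leq\ell_\xi^+,\ |z-\xi|\leq\ell\}$. These \emph{cones} are disjoint by (M1). Let $M=M_\xi$ on $\mathcal C_\xi$, and $M=0$ outside the cones.

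\begin{proposition}\label{prop:norm}
We have
\begin{gather}
\frac14\int M^2d\nu=\Gamma+O(\La^3),\label{eq:Ma}\\
\int(\bar F[\phi_{z,\ell}]-M)^2d\nu\lesssim\La^3,\label{eq:Mb}\\
\int|M|\Big(|\bar F[\phi_{z,\ell}]-M|+|\langle F,\phi_{z,\ell}^\flat\rangle-M|\Big)d\nu\lesssim\La^3.\label{eq:Mc}
\end{gather}
\end{proposition}

The proof uses the following lemma, proven in Section \ref{sec:lemma}. Fix $\varepsilon_1>0$ so that the points within $\varepsilon_1R(z)$ of $z$ always lie in the block of $z$ or its two neighbors.

\begin{lemma}\label{lem:coef}
There are absolute constants $C_1\geq1$ and $0<\varepsilon_2<\varepsilon\varepsilon_1$ with the following property. Suppose that $\varepsilon_1R(z)<\ell<\varepsilon_2W(z)$, so that $z$ is regular. Let $\xi$ be a rational point of least denominator $q$ within $C_1\ell$ of $z$. Then $\ell^2\gtrsim L/q$ and
$$
\langle F,\phi_{z,\ell}^\flat\rangle=M_\xi(z,\ell)+O\Big(\eta(\rho,\ell/L)+\frac{\La R^2}L+\frac{\La\ell}W\Big),
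$$
where $\rho,R,L,W$ are evaluated at $z$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
We first note which parts of the functions $M_\xi$ are negligible. Consider $\int M_\xi^2d\nu$ over $\ell^2\gtrsim L/q$. It vanishes unless $q^3\lesssim L$, and it is always $O(\La^3/q^2)$. By Lemma \ref{lem:Gamma}, for each $q$ only $O(1)$ points have $L>q^2W$. If $L<\La^{10}q^3$, the integral is $O(q^{-2}\ln^3\La)$. The same bound holds for the part $\ell>\ell_\xi^+$ when $\xi$ is major. Therefore
\begin{equation}\label{eq:minor}
\sum_{\xi\text{ not major}}\int_{\ell^2\gtrsim L/q}M_\xi^2\,d\nu+\sum_{\xi\text{ major}}\int_{\ell>\ell_\xi^+}M_\xi^2\,d\nu\lesssim\La^3 .
\end{equation}

\emph{Proof of \eqref{eq:Ma}.} For every rational point,
$$
\frac14\int_{\ell^2\geq\La L/q}M_\xi^2d\nu=\frac1{24\pi^2q^2}\ln_+^3\frac L{\La q^3}.
$$
By \eqref{eq:minor} we may sum this over all rational points. The function $\ln_+^3(L(x)/\La q^3)$ has size and variation $O(\La^3)$ on $\cO$, by \eqref{eq:L}. By M\"obius inversion on each monotone branch of $\rho$, its sum over the points of denominator $q$ is
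$$
\varphi(q)\int_\cO\ln_+^3\Big(\frac{L(x)}{\La q^3}\Big)\frac{dx}{L(x)}+O(\sqrt q\,\La^3),
$$
where $\varphi$ is Euler's function. From $\sum_{q\leq X}\varphi(q)/q^2=\frac6{\pi^2}\ln X+O(1)$ we get, by partial summation,
$$
\sum_q\frac{\varphi(q)}{q^2}\ln_+^3\frac X{q^3}=\frac{\ln_+^4X}{2\pi^2}+O(\ln_+^3X).
$$
Taking $X=L(x)/\La$ proves \eqref{eq:Ma}.

\emph{Two error sums.} For $\ell>\varepsilon_1R(z)$ put
$$
\mathcal S(z,\ell)=\sum_B\epsilon_B\frac{|B|}\ell+\sum_{\xi\text{ major}}\frac\La q\,\frac{|U_\xi|}\ell .
$$
Here only the intervals $B$ and $U_\xi$ contained in $[z-C\ell,z+C\ell]$ are included, with $C$ a large absolute constant. Since $R$ is Lipschitz, this includes every $B$ for which $B^*$ meets the support of $\nabla\phi^\flat_{z,\ell}$.

Each sum has the form $\sum a_I|I|/\ell$ over disjoint intervals $I$, with $\sum a_I^2\lesssim\La^3$. Its square is $\lesssim\sum a_I^2|I|/\ell$. For fixed $I$, the integral of $(|I|/\ell)^{1/2}$ against $\nu$, over the set where $I$ is included, is $O(1)$. On $\mathcal C_\xi$ all included intervals have length $O(\ell_\xi)$, by (M1) and (M2). Putting $\kappa=(\ell_\xi/\ell)^{1/2}$ on $\mathcal C_\xi$, we obtain
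\begin{equation}\label{eq:S}
\int\mathcal S^2d\nu\lesssim\La^3,\qquad\sum_\xi\int_{\mathcal C_\xi}\frac{\mathcal S^2}\kappa d\nu\lesssim\La^3,\qquad\sum_\xi\int_{\mathcal C_\xi}\kappa M^2d\nu\lesssim\sum_\xi\frac{\La^2}{q^2}\lesssim\La^3 .
\end{equation}

\emph{Proof of \eqref{eq:Mb}.} We consider three regions. The cones lie in the third.

First let $\ell\leq\varepsilon_1R(z)$ and $z\in B$. Since $\int\phi=0$, Lemma \ref{lem:spread}(ii) gives $|\bar F[\phi_{z,\ell}]|\lesssim\epsilon_B\ell/|B|$. This region contributes $O(\sum\epsilon_B^2)$.

Next let $\ell>\varepsilon_1R(z)$ and $\ell\geq\varepsilon_2W(z)$. The oscillation bound of Lemma \ref{lem:spread}(ii) and \eqref{eq:crude} give $|\bar F[\phi_{z,\ell}]|\lesssim\La+\mathcal S$. The part $\ell\leq n^3$ of this region has measure $O(\La)$. For $\ell>n^3$ we have $|\bar F[\phi_{z,\ell}]|\lesssim n^2\ell^{-1}\one_{|z|\leq2\ell}$, because $\int\bar F=0$. So this region contributes $O(\La^3)$.

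In the remaining region Lemma \ref{lem:coef} applies, and parts (ii) and (iii) of Lemma \ref{lem:spread} give
\begin{equation}\label{eq:III}
\bar F[\phi_{z,\ell}]=\langle F,\phi^\flat_{z,\ell}\rangle+\sum_{\xi:\ \ell_\xi>\ell}\langle G_\xi,\phi^\flat_{z,\ell}\rangle+O(\mathcal S).
\end{equation}
The terms with $\ell_\xi\leq\ell$ have been absorbed in $\mathcal S$ by \eqref{eq:G}. The square of the error in Lemma \ref{lem:coef} has integral $O(\La^3)$, by Lemma \ref{lem:sums} and $\int_\cO dx/W\lesssim\La$. By (M1), the point selected in that lemma is $\xi$ whenever $\xi$ is major and $|z-\xi|\leq\ell\leq\ell_\xi^+$.

In view of \eqref{eq:minor}, it remains to show that $G_\xi$ cancels $M_\xi$ when $\ell<\ell_\xi$. Both terms vanish unless $|z-\xi|\leq4\ell_\xi$, and these sets are disjoint. On such a set $\ell\gtrsim\ell_\xi/\La$ by (M3). So \eqref{eq:G} gives
$$
|\langle G_\xi,\phi^\flat_{z,\ell}\rangle+M_\xi|\lesssim\frac{\ln\La}q\one_{|z-\xi|\leq2\ell}+\frac\La q\,\frac\ell{\ell_\xi}.
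$$
The square of the right side has integral $O(\La^2/q^2)$ over this set. Summing over $\xi$ proves \eqref{eq:Mb}.

\emph{Proof of \eqref{eq:Mc}.} On a cone the sum in \eqref{eq:III} vanishes, by (M1). So both differences are $O(\eta+\La\ell/W+\La R^2/L+\mathcal S)$. Since $\ell\lesssim W/\La$ on the cones, the first two terms have $L^2$ norm $O(\La)$ there, while $M$ has norm $O(\La^2)$.

For the other two terms use the Cauchy--Schwarz inequality with weight $\kappa$. The term $\mathcal S$ is covered by \eqref{eq:S}. For the term $\La R^2/L$ we use $R\leq\ell_\xi$ and
$$
\int_\cO\int_{\varepsilon_1R}^\infty\frac{\La^2R^4}{L^2}\Big(\frac\ell R\Big)^{1/2}\frac{d\ell\,dz}{\ell^2}\lesssim\La^2\int_\cO\frac{R^3}{L^2}dz\lesssim\La^3 .\qedhere
$$
\end{proof}

\subsection{Proof of the lemma}\label{sec:lemma}
We prove Lemma \ref{lem:coef}. Put $\omega=\ell/L$, $\eta=\eta(\rho(z),\omega)$ and $D_0=\eta/\omega$. Testing with the fraction that defines $R$ gives $\eta\leq R^2/L+R\omega$. Hence $1\leq D_0\lesssim R\lesssim\ell$. Choose $C_1$ so that $\ell+4D_0\leq C_1\ell$, and then $\varepsilon_2$ so that $C_1\ell\leq W/100$.

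The argument for \eqref{eq:repel}, applied to the fraction $p_0/q_0$ that defines $\eta$, gives the first inequality in
\begin{equation}\label{eq:eta}
1/q\lesssim\eta\lesssim1/q+q\omega .
\end{equation}
The second follows by testing with $\rho(\xi)$. In particular $1/q\lesssim\ell^2/L$.

Complete $e_1=(q_0,p_0)$ to a basis of $\mathbb Z^2$ by a vector $e_2$ whose first coordinate lies in $[0,q_0]$. Each of the vectors $(s_1,s_2)=e_1,e_2,e_1+e_2$ satisfies
\begin{equation}\label{eq:basis}
|s_1|\leq2D_0,\qquad|s_2-s_1\rho(z)|\leq2D_0\omega .
\end{equation}

\emph{Reduction to a lattice sum.} We have
$$
\langle F,\phi^\flat_{z,\ell}\rangle=\sum_dJ(d)\int\sigma_d(\lfloor x\rfloor)\big(\phi_{z,\ell}(x+d)-\phi_{z,\ell}(x)\big)dx .
$$
Insert a smooth dyadic partition of unity in $d$. Its first member equals $1$ for $d\leq2D_0$ and vanishes for $d\geq4D_0$. The middle members live on $d\asymp D$ with $2D_0\leq d\leq W/4$. The last lives on $d\gtrsim W$ and contributes $O(\ell/W)$. In the other members, replacing $\sigma_d(\lfloor x\rfloor)$ by $\sigma_d(x)$ costs
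$$
\lesssim\sum_{d\leq W}J(d)\min(1,d/\ell)(1+d\omega)\lesssim\La/\ell+\La\omega\lesssim\La R^2/L+\La\ell/W .
$$
We used that $\sigma_d$ has variation $O(1+d\omega)$ near the support of the integrand, and that $R^3\geq L$.

Let $\Phi$ be the compactly supported primitive of $\phi_{z,\ell}$. For $x<y$ within $W/2$ of $z$, use the real coordinates $d=y-x$ and $p=H(y)-H(x)$. Put $f(d,p)=J(d)(\Phi(y)-\Phi(x))$, extended by zero. The function $\sigma_d=1-2m_d+2\lfloor m_d\rfloor$ jumps when $m_d$ crosses an integer. So after integration by parts the term with index $d$ is
\begin{equation}\label{eq:lattice}
-2\sign\rho'(z)\Big(\sum_{p\in\mathbb Z}f(d,p)-\int f(d,p)\,dp\Big).
\end{equation}

\emph{The first member.} Here $|f|\lesssim1/d$, and $f=0$ unless $p/d$ lies in the image of $[z-C_1\ell,z+C_1\ell]$ under $\rho$. This image has length $O(\omega)$. So the integrals in \eqref{eq:lattice} contribute $O(D_0\omega)=O(\eta)$. By Lemma \ref{lem:triangle}, so do the lattice points with $p/d\neq\rho(\xi)$.

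The remaining lattice points have $q|d$ and $x\leq\xi\leq y$. Hence $f=d^{-1}(\phi_{z,\ell}(\xi)+O(d/\ell+d^{-2}))$ at these points. Their sum is $q^{-1}\ln_+(D_0/q)\phi_{z,\ell}(\xi)+O(1/q)$. By \eqref{eq:eta}, $\ln_+(D_0/q)=\ln_+(1/q^2\omega)+O(1)$. So the first member gives $M_\xi+O(\eta)$.

\emph{The middle members.} Let $f_D$ be $f$ multiplied by the member living on $d\asymp D$. It is smooth, and its support has area $O(D^2\omega)$. Let dots denote derivatives along a vector satisfying \eqref{eq:basis}. Then
$$
\dot y=\dot x+s_1,\qquad\dot x=\frac{s_2-s_1\rho(y)}{\rho(y)-\rho(x)},\qquad
\ddot y=\ddot x=\frac{\rho'(x)\dot x^2-\rho'(y)\dot y^2}{\rho(y)-\rho(x)} .
$$
On the support, $|\rho(y)-\rho(x)|\asymp D/L$, $|\rho(y)-\rho(z)|\lesssim(D+\ell)/L$ and $|\rho'(y)-\rho'(x)|\lesssim D/LW$.

If $D\leq\ell$, these give $|\dot x|\lesssim\ell D_0/D$ and $|\ddot x|\lesssim\ell D_0^2/D^2$. Writing $\Phi(y)-\Phi(x)$ as $d$ times the mean of $\phi_{z,\ell}$ over $[x,y]$, we get $|\ddot f_D|\lesssim D_0^2/D^3$. If $D>\ell$, they give $|\dot x|\lesssim D_0$ and $|\ddot x|\lesssim D_0^2/D$, whence $|\ddot f_D|\lesssim D_0^2/\ell D^2$. Therefore
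$$
\iint|\ddot f_D|\lesssim\eta D_0/D+R^2/L .
$$
By polarization the same bound holds for the mixed derivative along $e_1$ and $e_2$.

The Euler--Maclaurin formula in the basis $e_1,e_2$ bounds $|\sum_{\mathbb Z^2}f_D-\iint f_D|$ by a constant times the integrals of these second derivatives. The one-dimensional formula bounds $|\sum_d\int f_D\,dp-\iint f_D|$ by a constant times $\iint|\partial_{e_1}^2f_D|$, since $q_0\geq1$. Summing over dyadic $D$, the middle members contribute $O(\eta+\La R^2/L)$. \qed

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{The correction to the limit shape}
Define
$$
u=-\frac12\int M\,\phi_{z,\ell}\,d\nu .
$$
This function is smooth and compactly supported in $\cO$. It satisfies $\int u=0$ and $|u|\lesssim\La^2$. By \eqref{eq:frame} and the Cauchy--Schwarz inequality, $\QR(u)\leq\frac14\int M^2d\nu\lesssim\La^4$ and $\bar F[u]+\QR(u)\geq-\frac14\int\bar F[\phi_{z,\ell}]^2d\nu$. So Proposition \ref{prop:norm} yields
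\begin{gather}
\langle F,u^\flat\rangle+\QR(u)\leq-\Gamma+O(\La^3),\qquad \bar F[u]+\QR(u)\geq-\Gamma-O(\La^3),\label{eq:u1}\\
|\bar F[f]+2\QR(u,f)|\lesssim\La^{3/2}\QR(f)^{1/2}\label{eq:u2}
\end{gather}
for all compactly supported Lipschitz $f$.

Write $f_j$ for the mean of $f$ on $B_j$, and put
$$
\QB(f)=\sum_{j\geq i+3}K_{ij}(f_j-f_i)^2 .
$$
By Jensen's inequality, the quadratic form $\QR-\QB$ is nonnegative.

\begin{lemma}\label{lem:near}
We have
$$
\QR(u)-\QB(u)+\sum_{j\geq i+3}K_{ij}\Big(\frac{|B_i|+|B_j|}{d_{ij}}\Big)^{1/2}(u_j-u_i)^2\lesssim\La^3 .
$$
\end{lemma}

\begin{proof}
For $j\geq i+3$ we have $(y-x)^{-2}=d_{ij}^{-2}(1+O((|B_i|+|B_j|)/d_{ij}))$ on $B_i\times B_j$. The mean of $(u(y)-u(x))^2$ on this product is $(u_j-u_i)^2$ plus the variances of $u$ on the two blocks. The variance on $B$ is at most the part of $\QR(u)$ coming from $B\times B$. By \eqref{eq:rows}, it therefore suffices to bound
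$$
\mathcal N=\iint\min\Big(1,\frac{R(x)+R(y)}{|x-y|}\Big)^{1/2}\Big(\frac{u(x)-u(y)}{x-y}\Big)^2dx\,dy .
$$
Put $s=|x-y|/\ell$. Then $|\phi_{z,\ell}(x)-\phi_{z,\ell}(y)|\lesssim\min(1,s)$. The Cauchy--Schwarz inequality with weight $\min(s,1/s)^{1/2}$ gives
$$
(u(x)-u(y))^2\lesssim\int M^2\min(s^{3/2},s^{1/2})\big(\one_{|x-z|\leq\ell}+\one_{|y-z|\leq\ell}\big)d\nu .
$$
On $\mathcal C_\xi$, when the integrand is nonzero and $s\ell\leq W/4$, (M2) gives $R(x)+R(y)\lesssim\ell_\xi\sqrt{1+s}$. Integrating over $x$ and $y$ first, we obtain
$$
\mathcal N\lesssim\sum_\xi\int_{\mathcal C_\xi}M^2\Big(\Big(\frac{\ell_\xi}\ell\Big)^{1/4}+\Big(\frac\ell W\Big)^{1/2}\Big)d\nu\lesssim\sum_\xi\frac{\La^2}{q^2}\lesssim\La^3 .\qedhere
$$
\end{proof}

Call a block $B$ \emph{active} if $B^*$ meets $[\xi-2\ell,\xi+2\ell]$ for some major $\xi$ and some $\ell\in[\ell_\xi,\ell_\xi^+]$; here we take $B^*$ closed. Active blocks are regular, and $u=0$ on $B^*$ for all other blocks. For an active block choose the pair $(\xi,\ell)$ with least $\ell$, and put $\beta_B=\La R_B/q\ell$. Then
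\begin{equation}\label{eq:beta}
\max_{B^*}|u'|\lesssim\beta_B/R_B\leq\ell_\xi/L,\qquad\beta_B\lesssim\La\delta_B .
\end{equation}
To see the first bound, note that $|u'|$ is at most a constant times the integral of $\La/q'\ell'$ against $d\ell'/\ell'$, taken over all such pairs $(\xi',\ell')$. The pairs with $\xi'=\xi$ give $O(\La/q\ell)$. For $\xi'\neq\xi$ we have $|\xi-\xi'|\lesssim\ell'$, so \eqref{eq:sep} gives $1/q'\ell'\lesssim q/L\leq1/\La q\ell$. By (M1), at most one $\xi'$ occurs for each $\ell'$, so these pairs also give $O(\La/q\ell)$. The middle bound holds because $\ell\geq\ell_\xi$, and the last is (M3).

\subsection{The upper bound}
Let $\lambda\in\mathbb Y^n_N$ and $v=h_\lambda-H$. This sequence is supported in $[-3n,3n]$. Put $f_j=v_{B_j}-u_j$, and define a continuous function with these block means by
$$
f(x)=f_j+(f_{j-1}-f_j)(1-s)(1-3s),\qquad x=x_j+s|B_j|,\quad0\leq s\leq1 .
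$$
Put
$$
Z=\QB(f),\qquad\cD_j=\cD(B_j,B_{j+2}),\qquad X=\sum_j\cD_j .
$$
Comparing $f_{j-1}$ and $f_j$ with $f_{j+3}$ shows that $\sum(f_j-f_{j-1})^2\lesssim Z$. With \eqref{eq:rows} this gives $\QR(f)\lesssim Z$. Moreover $\max|f_j|^2\lesssim\La\QR(f)$. This follows by comparing the means of $f$ along $O(\La)$ adjacent intervals of doubling lengths, which start at $B_j$ and end outside the support.

We estimate the terms in Lemma \ref{lem:spread}(i). For $I\subset B=B_j$ we have $|I|\,\cD(I,B_{j+2})\leq|B|\cD_j$. So Lemma \ref{lem:coupling} and the bound $|t|\leq1+\sqrt\cD$ give
$$
\Big|\sum_{x\in I}(v(x)-v_B)\Big|\lesssim|B|\big(\Delta_B+\delta_{B_{j+2}}+\cD_j^{1/2}\big),\qquad
\sum_{x\in B}|v(x)-v_B|\lesssim|B|\big(1+\cD_j^{1/2}\big).
$$
Use the first estimate and summation by parts for $F_1$ in Lemma \ref{lem:spread}(ii), and the second estimate for $F_2$. By \eqref{eq:Delta} and \eqref{eq:rows},
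$$
\langle\tilde F,v\rangle=\bar F[u+f]+O(\La^3+\La^{3/2}X^{1/2}).
$$
The second estimate also gives $\sum|v|/W\lesssim\La^3+\La^{3/2}(X+Z)^{1/2}$.

Next apply Lemma \ref{lem:coupling} to the pairs $B_i,B_j$ with $j\geq i+3$ in which at least one block meets $[-3n,3n]$. Over these pairs $\sum K_{ij}(\delta_{B_i}+\delta_{B_j})^2\lesssim\La$. Hence
$$
\sum_{j\geq i+3}K_{ij}\cD(B_i,B_j)\geq\QB(u+f)-O\big(\La^{1/2}(\La^2+Z^{1/2})\big).
$$
The pairs with $j=i+2$ contribute at least $\varepsilon_3X$, for an absolute $\varepsilon_3\in(0,1)$.

Finally, Lemma \ref{lem:near} and the Cauchy--Schwarz inequality for $\QR-\QB$ give
$$
\QB(u+f)=\QR(u)+2\QR(u,f)+Z+O(\La^3+\La^{3/2}Z^{1/2}).
$$
Insert these estimates, together with \eqref{eq:u1} and \eqref{eq:u2}, into Lemma \ref{lem:spread}(i) and Proposition \ref{prop:formula}. We get
\begin{align}
-\ln\mathbb P^n_N(\lambda)&\geq n\gamma(c)+\Psi-\Gamma+\varepsilon_3(X+Z)-O\big(\La^3+\La^{3/2}(X+Z)^{1/2}\big)\notag\\
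&\geq n\gamma(c)+\Psi-\Gamma-O(\La^3).\label{eq:upper}
\end{align}

\subsection{The lower bound}
Assume $N\geq\La$. Let $\tau$ be uniform in $[0,1)$, and put
$$
h=\lfloor H+u^\flat+\tau\rfloor,\qquad v=h-H .
$$
By \eqref{eq:beta}, \eqref{eq:L} and $\ell_\xi\leq W/\La^4$, we have $|\nabla u^\flat|\leq\frac1{10}\min(\nabla H,1-\nabla H)$. So $\nabla h\in\{0,1\}$. Also $v=0$ outside $[a,b]$. Thus $h$ represents a diagram with at most $N$ rows.

We have $\mathbb Ev=u^\flat$. On an edge put $s=u^\flat(x+d)-u^\flat(x)$. The integer $k$ is a random rounding of $m+s$ to an adjacent integer, with mean $m+s$. So \eqref{eq:defect} gives
\begin{equation}\label{eq:ED}
\mathbb E\cD=2\sum_{p>m}(m+s-p)_++2\sum_{p\leq m}(p-m-s)_+ .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\sum_{x,d}J(d)\,\mathbb E\cD\leq\QR(u)+O(\La^3).
\end{equation}

\emph{Edges from $B_i$ to $B_j$ with $j\geq i+3$.} Put $g_i=\La\delta_{B_i}$ if $B_i$ is active, and $g_i=0$ otherwise. Then $\sum g_i^2\lesssim\La^3$. We may assume that one of the two blocks is active, since otherwise $s=0$.

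Let $s_0=u_j-u_i$. For some $g\lesssim g_i+g_j$ we have $|s-s_0|\leq g$ by \eqref{eq:beta}. Moreover, for a uniformly chosen edge, $m$ can be coupled to within $g$ with a variable $m'$ that is uniform modulo $1$. If $s_0\geq0$, then \eqref{eq:ED} is at most
$$
2\sum_{p>m'-g}(m'+s_0+2g-p)_++2\sum_{p\leq m'+g}(p-m'+2g)_+ ,
$$
whose mean is $(s_0+3g)^2+9g^2$. The case $s_0<0$ is symmetric. So the mean of $\mathbb E\cD$ is at most $s_0^2+O(|s_0|g+g^2)$.

On these edges $J(d)=d_{ij}^{-2}(1+O((|B_i|+|B_j|)/d_{ij}))$. By Lemma \ref{lem:near} and \eqref{eq:rows},
$$
\sum_{|i-j|\geq3}K_{ij}|s_0|g_i\leq\Big(\sum K_{ij}s_0^2\Big(\frac{|B_i|}{d_{ij}}\Big)^{1/2}\Big)^{1/2}\Big(\sum K_{ij}g_i^2\Big(\frac{d_{ij}}{|B_i|}\Big)^{1/2}\Big)^{1/2}\lesssim\La^3 .
$$
The same two results handle the terms $s_0^2$ and $g^2$. So these edges contribute at most $\QB(u)+O(\La^3)$.

\emph{Edges from $B=B_i$ to $B_j$ with $j\leq i+2$.} Only active $B$ matter. Here $|s|\lesssim d\beta_B/R_B$, and \eqref{eq:ED} is at most $2|s|$ times the number of $p$ with $|p-m|\leq|s|$. Such $p$ satisfy $|p/d-\rho_B|\lesssim(\beta_B+\delta_B)/R_B$. Let $p'/q'$ have the least denominator in this interval of slopes. By Lemma \ref{lem:triangle}, the block contributes
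$$
O\big(\beta_B(\beta_B+\delta_B)+\La\beta_B/q'\big).
$$
The first term sums to $O(\La^3)$ by \eqref{eq:beta}. So does the second over the blocks with $\beta_B\leq\delta_B$, since then $1/q'\lesssim\delta_B$ by \eqref{eq:repel}.

Let $\beta_B>\delta_B$, and let $(\xi,\ell)$ be the pair defining $\beta_B$. Then $|p'/q'-\rho_B|\lesssim\ell_\xi/L$. There are two cases.
\begin{itemize}
\item If $p'/q'\neq\rho(\xi)$, then $1/qq'\lesssim\ell/L$. Hence $\La\beta_B/q'\lesssim\La^2R_B/L_B$, and these terms sum to $O(\La^2)$.
\item If $p'/q'=\rho(\xi)$, then $B$ lies within $O(\ell_\xi)$ of $\xi$, and $\La\beta_B/q'\leq\La^2R_B/q^2\ell_\xi$. These terms sum to $O(\La^2/q^2)$ for each $\xi$, and to $O(\La^3)$ in total.
\end{itemize}
This proves \eqref{eq:claim}. By \eqref{eq:split} and \eqref{eq:u1}, some value of $\tau$ gives
\begin{equation}\label{eq:trial}
Q(v)\leq\Psi-\Gamma+O(\La^3),\qquad|v|\lesssim\La^2 .
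\end{equation}

\emph{Adjusting the number of cells.} Since $\sum u^\flat=0$ and $b-a=4\sqrt n$, the diagram has $n+O(\sqrt n)$ cells. Call a site $x$ occupied if $\nabla h(x)=0$, and vacant otherwise. Moving a particle from an occupied site $x$ to a vacant site $x+r$ changes the number of cells by $r$. It also adds $\pm\one_I$ to $v$, where $I$ is an interval of length $|r|$. For $|r|\leq n$ this changes $Q(v)$ by
$$
O\Big(\La^2\sum_dJ(d)\min(d,|r|)\Big)=O(\La^3).
$$

On $[c\sqrt n,(c+1)\sqrt n]$, formula \eqref{eq:rho} gives $1/(1+c)\lesssim1-\rho\leq1/2$. So among any three consecutive sites of this interval one is vacant. Its middle third contains $\gtrsim\min(N,\sqrt n)\geq\La$ particles. Hence $O(1)$ moves of length at most $\sqrt n/4$ bring the number of cells to $n+O(1)$. A further $O(1)$ unit moves inside the interval make it exactly $n$.

The resulting diagram $\lambda\in\mathbb Y^n_N$ still satisfies \eqref{eq:trial}, and $v=0$ outside $[a,b]$. Proposition \ref{prop:formula} gives
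\begin{equation}\label{eq:lower}
-\ln\mathbb P^n_N(\lambda)\leq n\gamma(c)+\Psi-\Gamma+O(\La^3).
\end{equation}

\subsection{Conclusion}
For large $n$ and $N\geq\La$, the bounds \eqref{eq:upper} and \eqref{eq:lower} and Lemma \ref{lem:Psi} give
$$
-\ln\max_\lambda\mathbb P^n_N(\lambda)=n\gamma(c)+\alpha(c)\sqrt n-\Gamma+O(\La^3).
$$
The left side lies between $0$ and $\ln|\mathbb Y^n|=O(\sqrt n)$. Replacing $(n,N)$ by $(k^2n,kN)$ does not change $c$, so letting $k\to\infty$ shows that $\gamma(c)=0$. With Lemma \ref{lem:Gamma}, this proves Theorem \ref{thm:main} in the present range.

If $N<\La$, every term of the theorem is $O(\La^2)$. Indeed, $|\mathbb Y^n_N|\leq(n+1)^N$ and $\theta_c\lesssim1/c$. Also $\min(\rho,1-\rho)\lesssim1/c$ and $\mathfrak e(r)=\mathfrak e(1-r)\lesssim r\ln(2/r)$, so $\alpha(c)\sqrt n\lesssim N\La$. For bounded $n$, all terms are bounded uniformly in $N$. This completes the proof of Theorem \ref{thm:main}.

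For Corollary \ref{cor:Pl}, fix $n$ and let $N\to\infty$ in \eqref{eq:P} and in the theorem. We have $\alpha(0)=2\pi\int_0^1\mathfrak e(r)\sin\pi r\,dr$. The stated series follows by integrating each term by parts twice and using $\sum_{p=1}^{d-1}\sin(\pi p/d)=\cot(\pi/2d)$. \qed

\end{document}
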